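\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}

\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Pic}{\mathrm{Pic}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A sharp sum-product inequality for elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

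\begin{document}

\begin{abstract}
Let $\cC$ be a correspondence of bounded degree between non-isogenous complex elliptic curves $G$ and $H$. We prove that every finite set $A\subseteq G$ satisfies
\[ |A+A|\,|\cC(A)+\cC(A)|\geq |A|^{3-o(1)}, \]
uniformly in $G$, $H$ and $\cC$. The exponent $3$ is best possible. In particular, the generalised sum-product theorem of Bays--Breuillard holds for elliptic curves with any exponent below $3/2$.

We also prove a Solymosi-type inequality between the group law of an elliptic curve and addition, multiplication, or any other rational operation on its coordinates. The proofs use neither incidence geometry nor Freiman-type theorems. They combine the behaviour of the N\'eron--Tate height of a curve under translation with a combinatorial argument in Euclidean space.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A finite set should not be nearly closed under two unrelated group laws. The best known form of this principle is the prediction of Erd\H{o}s--Szemer\'edi \cite{ES} that one of $A+A$ and $A\cdot A$ has size $|A|^{2-o(1)}$. For sets of real numbers, Elekes \cite{El} obtained the exponent $5/4$, and Solymosi \cite{So} obtained $4/3$ by proving that
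\begin{equation}\label{soly}
|A+A|^2\,|A\cdot A|\gg |A|^4/\log |A|.
\end{equation}
Later work has raised the exponent slightly above $4/3$, see Cushman \cite{Cu}. The exponent $2$ is known for special families, such as integers with few prime factors \cite{ZZW}, while Bloom--Sawin--Schildkraut--Zhelezov \cite{BSSZ} have shown that it fails over $\R$.

Bays--Breuillard \cite{BB} extended the problem to any two non-isogenous connected algebraic groups $G,H$ of dimension $1$ over $\C$. A \emph{correspondence} between $G$ and $H$ is an irreducible curve $\cC\subseteq G\times H$ which dominates both factors. Its \emph{degree} is the sum of the degrees of the two projections, and for $A\subseteq G$ we write
\[ \cC(A)=\{b\in H : (a,b)\in\cC \text{ for some } a\in A\}. \]
Bays--Breuillard proved that
\begin{equation}\label{bb}
\max\{|A+A|,\,|\cC(A)+\cC(A)|\}\gg |A|^{1+\delta}
\end{equation}
for some $\delta>0$, and Chernikov--Peterzil--Starchenko \cite{CPS} showed that $\delta=1/21$ is admissible. Harrison--Mudgal--Schmidt \cite{HMS} then brought Diophantine geometry to the problem. Combining uniform Mordell--Lang with the weak polynomial Freiman--Ruzsa theorem \cite{GGMT}, they proved for $G\not\cong\G_a$ that
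\begin{equation}\label{hms}
|A+A|\leq K|A| \quad\text{implies}\quad |\cC(A)+\cC(A)|\gg_d |A|^2/K^{D},
\end{equation}
where $D$ is a large constant depending on the degree $d$ of $\cC$, see \cite[Theorem 2.3]{HMS}. This has the right order for bounded $K$, but it becomes trivial once $K\geq |A|^{1/D}$.

Our main result shows that for elliptic curves one may essentially take $D=1$.

\begin{theorem}\label{main}
Let $G$ and $H$ be non-isogenous elliptic curves over $\C$, and let $\cC$ be a correspondence of degree at most $d$ between them. Then every finite, non-empty set $A\subseteq G$ satisfies
\[ |A+A|\,|\cC(A)+\cC(A)|\gg_d |A|^3\exp\big(-8\sqrt{\log|A|}\,\big). \]
\end{theorem}

The exponent $3$ is optimal for every $G$, $H$ and $\cC$, since the left hand side is at most $2d^2|A|^3$ when $A$ is an arithmetic progression. For comparison, the incidence argument of Elekes corresponds to the exponent $5/2$. Theorem \ref{main} shows that every $\delta<1/2$ is admissible in \eqref{bb} for pairs of elliptic curves. This is well beyond any exponent we know of in the literature on the classical problem.

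Our second result treats a single elliptic curve and an arbitrary operation on its coordinates. Given a rational function $f\in\C(X_1,X_2)$ and a set $S\subseteq\P^1$, let $f(S,S)\subseteq\P^1$ be the set of values of $f$ at those points of $S\times S$ where it is defined.

\begin{theorem}\label{ronyai}
Let $G$ be an elliptic curve over $\C$, and let $\cC$ be a correspondence of degree at most $d$ between $G$ and $\P^1$. Let $f\in\C(X_1,X_2)$ have degree at most $d$ and depend on both variables. Then every finite set $A\subseteq G$ which is sufficiently large in terms of $d$ satisfies
\[ |A+A|^2\,|f(\cC(A),\cC(A))|\gg_d |A|^4\exp\big(-12\sqrt{\log|A|}\,\big). \]
\end{theorem}

Arithmetic progressions again show that the exponent $4$ is optimal. If $x$ is a Weierstrass coordinate on $G$, then Theorem \ref{ronyai} gives
\[ |A+A|^2\,\min\{|x(A)+x(A)|,\ |x(A)\cdot x(A)|\}\geq |A|^{4-o(1)}, \]
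which is the elliptic analogue of \eqref{soly}. For functions of the above shape, it replaces the factor $K^{O_d(1)}$ in the Elekes--R\'onyai type estimate \cite[Theorem 1.8]{HMS} by $K^2|A|^{o(1)}$, when that estimate is applied to the whole set $A$.

We do not know whether \eqref{bb} holds for elliptic curves with every $\delta<1$. Our argument depends on the N\'eron--Tate height being a quadratic form, and it says nothing new about the pair $(\G_m,\G_a)$.

We now describe the proof of Theorem \ref{main}. As in the work of Elekes, we add a point $P\in\cC$ lying above $A$ to a point $Q\in A\times\cC(A)$. If the theorem fails, then a typical sum $u=P+Q$ has many such representations. For a suitable origin and a suitable N\'eron--Tate norm on $G\times H$, we show that
\begin{equation}\label{sketch}
\|P-u\|^2\geq(\tfrac12-\eta)\|u\|^2
\end{equation}
for all but $O_d(\eta^{-4})$ algebraic points $P\in\cC$, whatever the value of $u$. On the other hand, $P$ and $Q$ are independent, with the same mean and the same variance. Hence the average of $\|P-u\|^2=\|Q\|^2$ is at most half that of $\|u\|^2$. The two constants agree exactly, so \eqref{sketch} is nearly an equality for most pairs $(P,Q)$. By perturbing $u$, we deduce that most representations of $u$ lie close to $u/2$ in any prescribed direction. This forces the number of points $P$ in a half-space to grow impossibly fast as the half-space is enlarged.

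Inequality \eqref{sketch} is a uniform, averaged form of Mumford's gap principle \cite{Mu}, and it can also be read as Zhang's inequality \cite{Zh} for the translate $\cC-u$. Quantitative results on small points of this kind go back to David--Philippon, see \cite{DP}. Since we need both the exact constant and a polynomial dependence on $\eta$, we give a proof. The uniformity in $G$ and $H$ comes from the gap principle of Gao--Ge--K\"uhne \cite{GGK}. The idea of passing to a small ball before using an angular separation is familiar from the bounds of Rankin and Elias for codes.

\subsection*{Outline}
In \S\ref{further} we state a covering theorem which underlies all our results, along with two further applications. We collect the necessary facts about heights in \S\ref{setup}, and we prove \eqref{sketch} in \S\ref{small}. The combinatorial argument occupies \S\ref{covering}. The results of \S\ref{intro} and \S\ref{further} are deduced in \S\ref{proofs}.

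\subsection*{Notation}
The expressions $X\ll_d Y$ and $X=O_d(Y)$ mean that $|X|\leq CY$ for a constant $C$ depending only on $d$. All group laws are written additively, and logarithms are natural.

\section{Further Applications}\label{further}

\subsection{Covering by curves}

Let $G$ and $H$ be elliptic curves, possibly isogenous or equal.

\begin{definition}
A line bundle $L$ on $G\times H$ is \emph{split} if $L\cong L_1\boxtimes L_2$, where $L_1$ and $L_2$ are line bundles of positive degree on $G$ and $H$. An irreducible curve $\cY\subseteq G\times H$ is \emph{proportional} to $L$ if $O(\cY)^{\otimes m}\cong L^{\otimes n}$ for some integers $m,n\geq1$.
\end{definition}

\begin{definition}
Let $B\subseteq G\times H$ be a finite, non-empty set with projections $A_1\subseteq G$ and $A_2\subseteq H$. We call $B$ \emph{balanced} if, for each $i\in\{1,2\}$, all fibres of $B\to A_i$ have the same size.
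\end{definition}

Graphs of bijections and cartesian products are balanced. These two cases of the following result will give Theorems \ref{main} and \ref{ronyai} respectively.

\begin{theorem}\label{cover}
Let $G,H$ be elliptic curves over $\C$, let $L$ be a split line bundle on $G\times H$, and let $B\subseteq G\times H$ be balanced, with projections $A_1,A_2$. Suppose that $B$ is a union of $R$ sets, each of which either is a single point or lies on an irreducible curve of degree at most $d$ proportional to $L$. Then
\[ R\,|A_1+A_1|\,|A_2+A_2|\gg_d |B|\,|A_1|\,|A_2|\exp\big(-8\sqrt{\log|B|}\,\big). \]
\end{theorem}

\subsection{Sum-product phenomenon}

We record what our results give for \eqref{hms}.

\begin{corollary}\label{few}
Let $G$ be an elliptic curve over $\C$, and let $H$ be a connected algebraic group of dimension $1$ which is not isogenous to $G$. Put $D=1$ if $H$ is an elliptic curve, and $D=2$ otherwise. Let $\cC$ be a correspondence of degree at most $d$ between $G$ and $H$, and let $\varepsilon>0$. If $A\subseteq G$ is sufficiently large in terms of $d$ and $|A+A|\leq K|A|$, then
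\[ |\cC(A)+\cC(A)|\gg_{d,\varepsilon}|A|^{2-\varepsilon}/K^{D}. \]
In particular, \eqref{bb} holds for every $\delta<1/(D+1)$.
\end{corollary}

In the formulation used by Bays--Breuillard, two group laws are compared through maps to the line. Here we can also allow isogenous curves.

\begin{corollary}\label{twolaws}
Let $G,H$ be elliptic curves over $\C$, and let $\varphi:G\to\P^1$ and $\psi:H\to\P^1$ be non-constant maps of degree at most $d$. Suppose that the curve $\varphi(a)=\psi(b)$ in $G\times H$ is irreducible. Then for every finite set $S\subseteq\P^1$ and every $\varepsilon>0$, one has
\[ |\varphi^{-1}(S)+\varphi^{-1}(S)|\;|\psi^{-1}(S)+\psi^{-1}(S)|\gg_{d,\varepsilon}|S|^{3-\varepsilon}. \]
\end{corollary}

The hypothesis holds for any two double covers with different branch loci, for example for $G=H$ with $\varphi=x$ and $\psi=x+1$. The case $\varphi=\psi$ shows that it cannot be omitted.

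\section{Setup}\label{setup}

In \S\ref{setup} and \S\ref{small}, all curves and points are defined over $\Qb$.

\subsection{Heights}

We write $h$ for the absolute logarithmic Weil height on $\P^1(\Qb)$. For a non-zero polynomial $f$ over a number field $k$, we put
\[ h(f)=\sum_v\frac{[k_v:\Q_v]}{[k:\Q]}\log M_v(f). \]
Here $M_v(f)$ is the Mahler measure of $f$ if $v$ is archimedean, and the largest absolute value of a coefficient otherwise. Each $M_v$ is multiplicative, and it does not increase when $f$ is replaced by its leading coefficient with respect to one variable. Hence $h(f)\geq0$. If $f$ has only one variable, then $h(f)$ is the sum of the heights of its roots. See \cite[\S1.6]{BG}.

The height $h(W)$ of a subspace $W\subseteq\Qb^n$ is the height of its vector of Pl\"ucker coordinates, with Euclidean norms at the archimedean places. It is at most the sum of the corresponding heights of the vectors in any basis, and $h(W)=h(W^\perp)$. See \cite[\S2.8]{BG}.

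Given elliptic curves $G,H$, we set
\[ h_0=\max\{1,h(j_G),h(j_H)\} \]
and choose short Weierstrass equations whose coefficients have height $O(h_0)$. On either curve, let $x$ be the first coordinate and let $\hh(a)=\lim 4^{-n}h(x(2^na))$. Then
\begin{equation}\label{naive}
\hh(a)=h(x(a))+O(h_0).
\end{equation}
The function $\hh$ extends to positive definite quadratic forms on $G(\Qb)\otimes\R$ and $H(\Qb)\otimes\R$.

\subsection{Intersection numbers}

We use Zhang's pairing $\cL\cdot\cM$ of integrable adelic line bundles on a smooth projective curve $\cX$ over $\Qb$, normalised so as not to depend on the field of definition. It is symmetric and bilinear. We need the following standard facts, for which see \cite{Zh}, \cite{CL} and \cite[\S9.5]{BG}, and also \cite{Ma} for (c).

\begin{enumerate}
\item[(a)] Let $\mathbf 1(c)$ denote a trivial bundle with constant metrics whose height function equals $c$. Then $\mathbf 1(c)\cdot\cM=c\deg\cM$.

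\item[(b)] The \emph{distance} between two adelic metrics on a line bundle is the sum over $v$, weighted as above, of $\sup\big|\log(\|\cdot\|_v/\|\cdot\|'_v)\big|$. If $\cL,\cL'$ are at distance at most $c$ and $\cM$ is semipositive, then $|\cL\cdot\cM-\cL'\cdot\cM|\leq c\deg\cM$.

\item[(c)] Let $\overline{O(1)}$ carry the semipositive metrics which define $h$. Let $\xi_1,\xi_2:\cX\to\P^1$ be non-constant, and let $f(X_1,X_2)$ be the equation of the cycle $(\xi_1,\xi_2)_*\cX$. Thus $f$ is a power of an irreducible polynomial, of degree $\deg\xi_2$ in $X_1$ and $\deg\xi_1$ in $X_2$. Then
\[ \xi_1^*\overline{O(1)}\cdot\xi_2^*\overline{O(1)}=h(f). \]

\item[(d)] Tate's limiting process gives a semipositive adelic line bundle $\cL_G$ on $G$, with height function $\hh$, at distance $O(h_0)$ from $x^*\overline{O(1)}$. If $t_a$ denotes translation by $a$, then
\[ [2]^*\cL_G-4\cL_G\quad\text{and}\quad t_{a+a'}^*\cL_G-t_a^*\cL_G-t_{a'}^*\cL_G+\cL_G \]
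are trivial bundles with constant metrics. The same holds for $H$.
\end{enumerate}

The distance bound in (d) holds because the coefficients and the resultant of the duplication map have height $O(h_0)$. Comparing height functions, the two constant bundles in (d) are $\mathbf 1(0)$ and $\mathbf 1(\hh(a+a')-\hh(a)-\hh(a'))$.

\subsection{Centred correspondences}

Let $\cY\subseteq G\times H$ be a correspondence whose projections to $G$ and $H$ have degrees $e_1$ and $e_2$. We call $\cY$ \emph{centred} if
\begin{equation}\label{centred}
\cY=e_2(\{0\}\times H)+e_1(G\times\{0\})\quad\text{in }\Pic(G\times H)\otimes\Q.
\end{equation}
In this case we give $V=(G\times H)(\Qb)\otimes\R$ the Euclidean norm
\begin{equation}\label{norm}
\|(a,b)\|^2=e_2\hh(a)+e_1\hh(b).
\end{equation}
We use the same letter for a point of $G\times H$ and for its image in $V$.

\subsection{The gap principle}

The following is the case of curves in a theorem of Gao--Ge--K\"uhne \cite[Theorem 1.2]{GGK}, which builds on work of Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}.

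\begin{theorem}\label{ggk}
Let $J$ be an abelian variety over $\Qb$ with a symmetric ample line bundle $L$, and let $Z\subseteq J$ be an irreducible curve which generates $J$ and is not a translate of an algebraic subgroup. There are constants $c_1,c_2>0$, depending only on $\dim J$ and $\deg_LZ$, such that at most $c_2$ points $P\in Z(\Qb)$ satisfy $\hh_L(P)\leq c_1\max\{1,h_{\rm Fal}(J)\}$.
\end{theorem}

A centred correspondence has self-intersection $2e_1e_2>0$. So neither it nor any of its translates is a coset, and all of them generate $G\times H$. We also have $h_0\ll\max\{1,h_{\rm Fal}(G\times H)\}$, see \cite{Si}. This gives the following.

\begin{lemma}\label{bog}
Let $\cY$ be a centred correspondence of degree at most $d$, and let $u\in(G\times H)(\Qb)$. Then all but $O_d(1)$ points $P\in\cY(\Qb)$ satisfy $\|P-u\|^2\gg_d h_0$.
\end{lemma}

\section{Small points on translates of a correspondence}\label{small}

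This section is devoted to the following estimate.

\begin{proposition}\label{ball}
Let $\cY$ be a centred correspondence of degree at most $d$. Then for every $u\in V$ and every $0<\eta<1/2$, one has
\[ \big|\{P\in\cY(\Qb):\|P-u\|^2<(\tfrac12-\eta)\|u\|^2\}\big|\ll_d\eta^{-4}. \]
\end{proposition}

We begin with an explicit version of Zhang's inequality for plane curves.

\begin{lemma}\label{interp}
Let $f\in\Qb[X_1,X_2]$ be a power of an irreducible polynomial, of degree $d_i\geq1$ in $X_i$, and let $m\geq2$ be an integer. Then all but at most $2md_1d_2$ zeros $(z_1,z_2)\in\Qb^2$ of $f$ satisfy
\begin{equation}\label{interpeq}
d_1h(z_1)+d_2h(z_2)\geq\Big(\frac12-\frac1m\Big)h(f)-d_1-d_2.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $f$ by $f^n$ multiplies both sides of \eqref{interpeq} by $n$, so we may assume that $f$ is irreducible. Let $U$ be the space of polynomials of degree less than $md_i$ in $X_i$ for $i=1,2$, with its monomial basis. Let $W\subseteq U$ consist of the multiples of $f$. Then
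\[ \dim W=(m-1)^2d_1d_2\quad\text{and}\quad r:=\dim W^\perp=(2m-1)d_1d_2. \]

We claim that $h(W)\geq h(f)\dim W$. Order the basis $fX_1^iX_2^j$ of $W$ lexicographically. At an archimedean place $v$, the norm of its exterior product is the product of the distances from each basis vector to the span of its predecessors. Each of these distances equals $\|fq\|_2$ for a polynomial $q$ with lexicographically leading coefficient $1$, and
\[ \|fq\|_2\geq M_v(fq)=M_v(f)M_v(q)\geq M_v(f). \]
At a finite place $v$, scale $f$ so that $M_v(f)=1$. The basis then remains independent over the residue field, so its exterior product has norm $1$. Summing over $v$ proves the claim.

Now take any $2md_1d_2$ distinct zeros of $f$. By B\'ezout's theorem on $\P^1\times\P^1$, a member of $U$ vanishing at all of them lies in $W$. Hence the evaluation functionals at some $r$ of these zeros form a basis of $W^\perp$. Evaluation at $(z_1,z_2)$ has height at most
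\[ m\big(d_1h(z_1)+d_2h(z_2)\big)+\tfrac12\log(m^2d_1d_2). \]
Since $h(W^\perp)=h(W)$, one of our zeros satisfies
\[ d_1h(z_1)+d_2h(z_2)\geq\frac{(m-1)^2}{m(2m-1)}h(f)-\frac{\log(m^2d_1d_2)}{2m}, \]
and this implies \eqref{interpeq}.
\end{proof}

Let $\cX$ be the normalisation of $\cY$, with projections $\pi_1:\cX\to G$ and $\pi_2:\cX\to H$. For $u=(a,b)\in(G\times H)(\Qb)$, we define
\[ \cL_a=\pi_1^*t_{-a}^*\cL_G,\qquad \cM_b=\pi_2^*t_{-b}^*\cL_H,\qquad I(u)=\cL_a\cdot\cM_b. \]
These bundles are semipositive, of degrees $2e_1$ and $2e_2$. Up to a constant factor, $I(u)$ is the canonical height of the curve $\cY-u$.

Given a power $N$ of $2$, consider the maps
\begin{equation}\label{xis}
\xi_1=x\big(N(\pi_1-a)\big)\quad\text{and}\quad\xi_2=x\big(N(\pi_2-b)\big)
\end{equation}
from $\cX$ to $\P^1$, of degrees $2N^2e_1$ and $2N^2e_2$. Let $f_{N,u}$ be the equation of $(\xi_1,\xi_2)_*\cX$. By (d), the bundles $\xi_1^*\overline{O(1)}$ and $\xi_2^*\overline{O(1)}$ lie at distance $O(h_0)$ from $N^2\cL_a$ and $N^2\cM_b$, up to bundles of the form $\mathbf 1(0)$. Applying (b) to each factor in turn and using (c), we obtain
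\begin{equation}\label{compare}
h(f_{N,u})=N^4I(u)+O_d(N^2h_0).
\end{equation}
Letting $N\to\infty$ shows that $I(u)\geq0$.

\begin{lemma}\label{translate}
For every $u\in(G\times H)(\Qb)$, one has $I(u)=I(0)+2\|u\|^2$. In particular, $I(u)\geq2\|u\|^2$.
\end{lemma}

\begin{proof}
Define bundles $\cF_a,\cF'_b$ of degree $0$ by
\[ \cL_a=\cL_0+\cF_a+\mathbf 1(\hh(a))\quad\text{and}\quad\cM_b=\cM_0+\cF'_b+\mathbf 1(\hh(b)). \]
By (d), they are additive in $a$ and $b$ up to bundles of the form $\mathbf 1(0)$. Expanding and using (a), we find that
\begin{equation}\label{expand}
I(u)-I(0)-2\|u\|^2=\cF_a\cdot\cM_0+\cL_0\cdot\cF'_b+\cF_a\cdot\cF'_b.
\end{equation}
The first two terms on the right are additive in $a$ and in $b$ respectively, and the third is biadditive. It suffices to show that their sum is bounded below. Indeed, the points $(na,0)$ and $(0,nb)$ with $n\in\mathbb Z$ then show that the first two terms vanish, and the points $(na,b)$ show that the third does too.

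In the rest of this proof, implicit constants may depend on $G,H,\cY$ but not on $u$. Write $\pi_2^*(b)=(p_1)+\dots+(p_{e_2})$ and $a_i=\pi_1(p_i)$. The roots of the leading coefficient of $f_{1,u}$ with respect to $X_2$ are the finite values among the $x(a_i-a)$, each counted twice. Hence \eqref{compare} and \eqref{naive} give
\[ I(u)\geq2\sum_i\hh(a_i-a)-O(1). \]
Restricting \eqref{centred} to $G\times\{b\}$, we see that $a_1+\dots+a_{e_2}$ is a torsion point. Thus
\[ \sum_i\hh(a_i-a)=e_2\hh(a)+\sum_i\hh(a_i). \]

To evaluate the last sum, consider the morphism $H\to\mathrm{Sym}^{e_2}\P^1=\P^{e_2}$ which sends $b$ to the binary form with roots $x(a_1),\dots,x(a_{e_2})$. The hyperplane of forms vanishing at $\infty$ pulls back to $2\pi_{2*}\pi_1^*(0)$. By \eqref{centred}, this divisor equals $2e_1(0)$ in $\Pic(H)\otimes\Q$. Since $\hh$ is a height for the divisor $2(0)$, functoriality of heights gives
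\[ \sum_i\hh(a_i)=\sum_ih(x(a_i))+O(1)=e_1\hh(b)+O(1). \]
Therefore $I(u)\geq2\|u\|^2-O(1)$, and \eqref{expand} is bounded below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ball}]
The group $(G\times H)(\Qb)$ is divisible, so its image is dense in $V$. As the inequality in the statement is strict, we may assume that $u\in(G\times H)(\Qb)$.

Apply Lemma \ref{interp} to $f_{N,u}$, for which $d_1=2N^2e_2$ and $d_2=2N^2e_1$. The maps \eqref{xis} have degree $O_d(N^2)$. So all but $O_d(mN^6)$ points of $\cX$ are sent to points of $\Qb^2$ satisfying \eqref{interpeq}. If such a point lies above $P\in\cY$, then by \eqref{naive} the left hand side of \eqref{interpeq} equals
\[ 2N^4\|P-u\|^2+O_d(N^2h_0). \]
Moreover, \eqref{compare} and Lemma \ref{translate} give
\[ h(f_{N,u})\geq2N^4\|u\|^2-O_d(N^2h_0). \]
It follows that
\[ \|P-u\|^2+O_d(h_0/N^2)\geq\Big(\frac12-\frac1m\Big)\|u\|^2. \]
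After discarding $O_d(1)$ further points, Lemma \ref{bog} gives $h_0\ll_d\|P-u\|^2$, and so
\[ \big(1+O_d(N^{-2})\big)\|P-u\|^2\geq\Big(\frac12-\frac1m\Big)\|u\|^2. \]
We now take $m=\lceil2/\eta\rceil$, and we choose $N$ with $N^2\ll_d1/\eta$ so that the factor on the left is at most $1+\eta$. Then $\|P-u\|^2\geq(\frac12-\eta)\|u\|^2$ with $O_d(\eta^{-4})$ exceptions.
\end{proof}

\section{Covering balanced sets}\label{covering}

In this section we prove Theorem \ref{cover}. All implicit constants depend only on $d$. We put
\[ M=\frac{|B|\,|A_1|\,|A_2|}{R\,|A_1+A_1|\,|A_2+A_2|}. \]
We may assume that $M$ is sufficiently large in terms of $d$, and we will show that $\log M\leq8\sqrt{\log|B|}$.

\subsection{Reductions}

The data in Theorem \ref{cover} are defined over a finitely generated $\Qb$-subalgebra of $\C$. After inverting one element of this algebra, $G$ and $H$ extend to elliptic schemes, and the points of each $A_i$ extend to disjoint sections. We may also arrange that $L_1,L_2$ extend, that each of the given curves extends to a flat family with geometrically integral fibres, and that the isomorphisms expressing proportionality extend. Specialising at a closed point preserves the hypotheses and the sizes of $B,A_1,A_2$, and it does not enlarge the sumsets. So we may assume that everything is defined over $\Qb$.

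Write $L_i\cong O(\ell_i(c_i))$, where $\ell_i=\deg L_i$. Translating $B$ and the curves by $-(c_1,c_2)$, we may assume that $c_1=0$ and $c_2=0$. Each of our curves is then a centred correspondence with $e_2:e_1=\ell_1:\ell_2$, so the norms \eqref{norm} are all proportional. We fix one of them, and note that Proposition \ref{ball} is unaffected by rescaling the norm.

Partition $B$ into at most $R$ classes, each of which is a single point or lies on one of our curves. Let
\[ T=A_1\times A_2\quad\text{and}\quad\Omega=B\times T, \]
and choose $(P,Q)\in\Omega$ uniformly at random. Then $P$ and $Q$ are independent. Write $P_1,P_2$ and $Q_1,Q_2$ for their components in the two orthogonal summands of $V$. Since $B$ is balanced, $P_i$ and $Q_i$ have the same distribution.

A \emph{fibre} is a non-empty set consisting of all $(P,Q)\in\Omega$ with $P$ in a given class and with a given sum $u=P+Q\in G\times H$. Within a fibre, $P$ determines $Q$, and $\|P-u\|=\|Q\|$. Since $u\in(A_1+A_1)\times(A_2+A_2)$, there are at most $|\Omega|/M$ fibres. Consequently
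\begin{equation}\label{principle}
\Pr(\mathcal E)\leq n/M\quad\text{if $\mathcal E\subseteq\Omega$ contains at most $n$ pairs from each fibre.}
\end{equation}

\subsection{Choosing a scale}

The heights of the points of $B$ could a priori vary wildly. Our first lemma rules this out.

\begin{lemma}\label{scale}
The norm may be rescaled so that
\[ \Pr(\|P\|>3)\ll1/M\quad\text{and}\quad\Pr(\|P\|\geq1/2)\geq1/4. \]
\end{lemma}

\begin{proof}
Let $\rho\geq0$ be minimal such that $\Pr(\|Q\|\leq\rho)\geq1/2$. If $\|Q\|\leq\rho$ and $\|P\|>3\rho$, then $u=P+Q$ satisfies $\|u\|>2\rho\geq2\|P-u\|$. By Proposition \ref{ball} with $\eta=1/4$, each fibre contains $O(1)$ such pairs. Thus \eqref{principle} and independence give $\Pr(\|P\|>3\rho)\ll1/M$.

Lemma \ref{bog} and \eqref{principle} give $\Pr(\|P\|=0)\ll1/M$. So $\rho>0$, and we rescale to make $\rho=1$. By minimality, $\Pr(\|Q\|\geq1)\geq1/2$. Hence $\Pr(\|Q_i\|\geq1/2)\geq1/4$ for some $i$, and the same holds for $P_i$.
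\end{proof}

\subsection{Near equality}

We define
\[ \Delta(P,Q)=\|Q\|^2-\tfrac12\|P+Q\|^2=\tfrac12\big(\|Q\|^2-\|P\|^2\big)-\langle P,Q\rangle. \]
Put $\tau=M^{-1/20}$. Let $\Omega_0$ be the set of $(P,Q)\in\Omega$ for which $P_1,P_2,Q_1,Q_2$ all have norm at most $3$ and $\Delta(P,Q)\leq\tau^2/4$.

\begin{lemma}\label{near}
One has $\Pr(\Omega\setminus\Omega_0)\ll M^{-1/10}$.
\end{lemma}

\begin{proof}
Form $P^*$ and $Q^*$ from $P$ and $Q$ by replacing each component of norm greater than $3$ by zero. By Lemma \ref{scale}, and since $P_i$ and $Q_i$ have the same distribution, some component is changed only with probability $O(1/M)$. The vectors $P^*,Q^*$ are independent, and they satisfy $\E P^*=\E Q^*$ and $\E\|P^*\|^2=\E\|Q^*\|^2$. Hence $\Delta^*=\Delta(P^*,Q^*)$ satisfies
\begin{equation}\label{mean}
\E\Delta^*=-\|\E P^*\|^2\leq0\quad\text{and}\quad|\Delta^*|\leq27.
\end{equation}

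Let $\eta=M^{-1/5}$. Suppose that no component is changed and that $\Delta^*<-\eta$. Then $u=P+Q$ satisfies $\|u\|^2\leq72$, and so
\[ \|P-u\|^2<\tfrac12\|u\|^2-\eta\leq\big(\tfrac12-\tfrac{\eta}{72}\big)\|u\|^2. \]
Proposition \ref{ball} and \eqref{principle} now give $\Pr(\Delta^*<-\eta)\ll\eta^{-4}/M=\eta$. Thus the negative part of $\Delta^*$ has mean $O(\eta)$, and by \eqref{mean} so does its positive part. By Markov's inequality,
\[ \Pr(\Delta^*>\tau^2/4)\ll\eta/\tau^2=M^{-1/10}.\qedhere \]
\end{proof}

\begin{lemma}\label{iso}
Let $w\in V$ be a unit vector. Each fibre contains $O(M^{2/5})$ pairs $(P,Q)\in\Omega_0$ with $|\langle P-Q,w\rangle|\geq\tau$.
\end{lemma}

\begin{proof}
By symmetry in $\pm w$, it suffices to count the pairs with $\langle P-Q,w\rangle\geq\tau$. Let $u$ be the sum attached to the fibre and put $u'=u+\tau w$. For each such pair, we have
\[ \|P-u'\|^2-\tfrac12\|u'\|^2=\Delta(P,Q)-\tau\langle P-Q,w\rangle+\tfrac12\tau^2\leq-\tfrac14\tau^2. \]
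Since $\|u'\|\leq\sqrt{72}+1<10$, it follows that
\[ \|P-u'\|^2<\big(\tfrac12-\tfrac{\tau^2}{400}\big)\|u'\|^2. \]
By Proposition \ref{ball}, there are $O(\tau^{-8})=O(M^{2/5})$ possibilities for $P$.
\end{proof}

\subsection{Growth of half-spaces}

We prune $\Omega_0$ by repeating the following two steps for as long as either of them removes a pair.
\begin{itemize}
\item If a fibre contains fewer than $M/100$ remaining pairs, remove them.
\item If some $P\in B$ occurs in fewer than $|T|/100$ remaining pairs, remove them.
\end{itemize}
Each fibre and each $P$ is used at most once, so at most $|\Omega|/50$ pairs are removed. Let $\Omega_1$ be the set which remains, and let $B_1$ be its projection to $B$. By Lemma \ref{near}, we have $\Pr(\Omega_1)\geq9/10$. Every fibre which meets $\Omega_1$ contains at least $M/100$ of its pairs, and every $P\in B_1$ occurs in at least $|T|/100$ of its pairs.

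\begin{lemma}\label{start}
There are a unit vector $w\in V$ and a real number $t$ such that the function $\ell(v)=\langle v,w\rangle-t$ satisfies
\[ \Pr(|\ell(Q)|\geq\tau)\leq1/200\quad\text{and}\quad\max_{P\in B_1}\ell(P)\geq1/8. \]
\end{lemma}

\begin{proof}
By Lemma \ref{scale}, some $(P',Q')\in\Omega_1$ has $\|P'\|\geq1/2$. Its fibre supplies at least $M/100$ points of $B_1$ on one of our curves. By Proposition \ref{ball} with $u=P'$ and $\eta=1/4$, one of them, say $P''$, satisfies $\|P''-P'\|\geq\|P'\|/2\geq1/4$. Let $w$ be the unit vector in the direction of $P''-P'$.

Lemmas \ref{near} and \ref{iso}, together with \eqref{principle}, give
\[ \Pr(|\langle P-Q,w\rangle|\geq\tau)\ll M^{-1/10}. \]
Since $P$ and $Q$ are independent, the same bound holds for some fixed value of $P$. Taking $t=\langle P,w\rangle$ for this value gives the first assertion. Finally $\ell(P'')-\ell(P')\geq1/4$, so $|\ell|\geq1/8$ at one of these two points. If necessary, we replace $(w,t)$ by $(-w,-t)$.
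\end{proof}

For $\sigma>0$, we write $S(\sigma)=\{P\in B_1:\ell(P)\geq\sigma\}$.

\begin{lemma}\label{growth}
If $\sigma\geq6\tau$, then $|S(\sigma/3)|\geq M^{1/2}|S(\sigma)|$.
\end{lemma}

\begin{proof}
Consider the pairs $(P,Q)\in\Omega_1$ with $P\in S(\sigma)$ and $|\ell(Q)|<\tau$. By Lemma \ref{start}, there are at least $|S(\sigma)||T|/200$ of them. Each satisfies
\[ \langle P-Q,w\rangle=\ell(P)-\ell(Q)\geq\tau. \]
By Lemma \ref{iso}, they therefore occupy $\gg M^{-2/5}|S(\sigma)||T|$ different fibres.

Take one of these fibres, containing such a pair $(P,Q)$. By Lemma \ref{iso} again, it contains at least $M/200$ pairs $(P',Q')\in\Omega_1$ with $|\ell(P')-\ell(Q')|<\tau$. As $P'+Q'=P+Q$, we have
\[ \ell(P')+\ell(Q')=\ell(P)+\ell(Q)\geq\sigma-\tau, \]
and so $\ell(P')\geq\sigma/2-\tau\geq\sigma/3$. All these pairs lie in $S(\sigma/3)\times T$. Since distinct fibres are disjoint, we get
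\[ |S(\sigma/3)||T|\gg M^{3/5}|S(\sigma)||T|. \]
The lemma follows because $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
The set $S(1/8)$ is non-empty by Lemma \ref{start}. We apply Lemma \ref{growth} with $\sigma=3^{-j}/8$ for each $j\geq0$ such that $\sigma\geq6\tau$. Since $M$ is large, the number $J$ of such $j$ satisfies
\[ J\geq\frac{\log(M^{1/20}/48)}{\log3}\geq\frac{\log M}{25}. \]
We obtain $|B|\geq M^{J/2}$. Thus $(\log M)^2\leq50\log|B|$, as required.
\end{proof}

\section{Proofs of main results}\label{proofs}

We begin with the case in which $B$ lies on a single curve.

\begin{proposition}\label{single}
The conclusion of Theorem \ref{main} holds for arbitrary elliptic curves $G,H$ over $\C$, provided that $O(\cC)$ is split.
\end{proposition}

\begin{proof}
Choose one point of $\cC$ above each element of $A$. At most $d$ of these points share a second coordinate. So they contain a set $B$, with $|A|/d\leq|B|\leq|A|$, on which both projections are injective. This set is balanced, and its projections lie in $A$ and $\cC(A)$. Apply Theorem \ref{cover} with $L=O(\cC)$ and $R=1$.
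\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\mathrm{Hom}(G,H)=0$, every line bundle on $G\times H$ has the form $L_1\boxtimes L_2$. For $O(\cC)$, the degrees of $L_1$ and $L_2$ are positive because $\cC$ dominates both factors. Thus Proposition \ref{single} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{twolaws}]
The curve $\cC$ given by $\varphi(a)=\psi(b)$ is the pullback of the diagonal of $\P^1\times\P^1$, and this pullback is reduced. So $O(\cC)\cong\varphi^*O(1)\boxtimes\psi^*O(1)$ is split. Apply Proposition \ref{single} to $A=\varphi^{-1}(S)$, for which $\cC(A)=\psi^{-1}(S)$.
\end{proof}

For Theorem \ref{ronyai}, we cover $A\times A$ by components of the level curves of $f$.

\begin{proof}[Proof of Theorem \ref{ronyai}]
Let $\cX$ be the normalisation of $\cC$, with projections $\pi:\cX\to G$ and $\varphi:\cX\to\P^1$. By adjunction, $\cX$ has genus $O_d(1)$. Write $f$ as a quotient of coprime bihomogeneous forms of bidegree $(m,n)$. Since $f$ depends on both variables, we have $m,n\geq1$. So these two forms have a finite, non-empty set of common zeros. It follows that the pencil on $\cX\times\cX$ defined by $F=f\circ(\varphi\times\varphi)$ has no fixed component and has at least one base point.

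Resolving the base points by $O_d(1)$ blow-ups, we obtain a smooth surface $\Sigma$ and a morphism $\Sigma\to\P^1$. Some exceptional curve dominates $\P^1$, and hence also dominates the intermediate curve in the Stein factorisation. That intermediate curve is therefore rational. Thus $F=\theta\circ F_0$, where $F_0:\Sigma\to\P^1$ has connected fibres and $\theta:\P^1\to\P^1$ is finite. Let $Z_s$, for $s\in\P^1$, be the members of the pencil on $\cX\times\cX$ defined by $F_0$. They satisfy
\begin{equation}\label{pencil}
O(Z_s)^{\otimes\deg\theta}\cong\varphi^*O(m)\boxtimes\varphi^*O(n).
\end{equation}
In particular, $\deg\theta\ll_d1$.

If $Z_s$ has irreducible support, let $\cY_s\subseteq G\times G$ be its image under $\pi\times\pi$. Pushforward preserves linear equivalence, and it sends vertical and horizontal divisors to vertical and horizontal divisors. So \eqref{pencil} shows that all the $\cY_s$ have degree $O_d(1)$ and are proportional to one split line bundle.

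The number of fibres of $F_0$ with reducible support is less than the Picard number of $\Sigma$, which is at most $b_2(\Sigma)\ll_d1$. Choose a lift $\tilde a\in\cX$ of each $a\in A$, and call $(a,a')\in A\times A$ \emph{exceptional} if $(\tilde a,\tilde a')$ is a base point of $F$ or lies on some $Z_s$ with reducible support. Each $Z_s$ has bidegree $O_d(1)$, so there are $O_d(|A|)$ exceptional pairs.

Every other pair lies on a curve $\cY_s$ with $\theta(s)\in f(\cC(A),\cC(A))$. We may therefore apply Theorem \ref{cover} to $B=A\times A$ with
\[ R\ll_d|f(\cC(A),\cC(A))|+|A|. \]
Since $8\sqrt2<12$, we find that
\[ R\,|A+A|^2\gg_d|A|^4\exp\big(-12\sqrt{\log|A|}\,\big). \]
Finally, $|\cC(A)|\geq|A|/d$, and $f(X_1,z)$ is non-constant for all but $O_d(1)$ values of $z$. As $A$ is large, this gives $|f(\cC(A),\cC(A))|\gg_d|A|$. Hence $R\ll_d|f(\cC(A),\cC(A))|$, which finishes the proof.
\end{proof}

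\begin{proof}[Proof of Corollary \ref{few}]
If $H$ is an elliptic curve, this follows from Theorem \ref{main}. Otherwise $H$ is $\G_a$ or $\G_m$. Let $\overline{\cC}$ be the closure of $\cC$ in $G\times\P^1$, and let $f$ be $X_1+X_2$ or $X_1X_2$ respectively. Then
\[ f(\overline{\cC}(A),\overline{\cC}(A))\subseteq(\cC(A)+\cC(A))\cup\{0,\infty\}, \]
where the sum is taken in $H$, and the result follows from Theorem \ref{ronyai}.
\end{proof}

\end{document}
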